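\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the integrability of the flux in scalar conservation laws with $L^1$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:\R\to\R^N$ be locally Lipschitz and $u_0\in L^1(\R^N)$. The problem
\begin{equation*}
\partial_t u+\dv f(u)=0\quad\text{in }(0,\infty)\times\R^N,\qquad u(0)=u_0,
\end{equation*}
has a semigroup solution. We answer the question, going back to Crandall (1972), whether it is an entropy solution in the sense of distributions. The flux $f(u)$ always lies locally in weak $L^1$. The answer is positive for all $f$ and $u_0$ when $N=1$. In any dimension it is positive under a logarithmic condition on $u_0$, which holds for $u_0\in L\log L$ if $f$ has polynomial growth. For $N\geq2$ the answer is negative in general, and the logarithm is optimal. For $N\geq3$ there is a smooth flux such that, for generic $u_0$, $f(u)$ is integrable on no open set. We also treat elliptic equations with a convection term of arbitrary growth.
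\end{abstract}

\section{Introduction}

Let $N\geq1$, $Q=(0,\infty)\times\R^N$ and $Q_T=(0,T)\times\R^N$. This article deals with the Cauchy problem
\begin{equation}
\partial_t u+\dv f(u)=0\quad\text{in }Q,\qquad u(0)=u_0,  \label{P}
\end{equation}
where $f=(f_1,\dots,f_N)$ is locally Lipschitz, $f(0)=0$, and $u_0\in L^1(\R^N)$. No growth, convexity or nondegeneracy condition is imposed on $f$. Two examples to keep in mind are the Burgers flux
\begin{equation}
f(r)=\Big(\frac{r^2}{2},\dots,\frac{r^{N+1}}{N+1}\Big),  \label{bur}
\end{equation}
and, for $N\geq2$, the oscillating flux
\begin{equation}
f(r)=\big(r^3L(r)\sin L(r),\;r^2,\;0,\dots,0\big),\qquad L(r)=\log(1+r^2).  \label{osc}
\end{equation}

For bounded data the problem was solved by Kruzhkov \cite{Kr}. Crandall \cite{Cr} constructed the contraction semigroup on the whole of $L^1(\R^N)$. He pointed out that its trajectories are not known to be entropy solutions, because $f(u)$ might not be locally integrable. The renormalized solutions of \cite{BCW} and the kinetic solutions of \cite{Pe} characterize these trajectories without giving a meaning to $\dv f(u)$. For fluxes of linear growth we refer to \cite{Pa}, and for the difficulties caused by data which grow at infinity to \cite{GoPa}.

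Serre and Silvestre \cite{SeSi} took up the question, and asked for the widest class of integrable data which produce an entropy solution. They proved by compensated integrability that, for the flux (\ref{bur}), the solution is bounded at positive times. They also obtained results for monomial fluxes with data in suitable spaces $L^p$, and an estimate for general nondegenerate fluxes. Integrability down to $t=0$ is a further matter, see \cite{Se}. To our knowledge no example with $u_0\in L^1(\R^N)$ and a nonintegrable flux was known.

We put
\begin{equation*}
F(k)=\max_{|r|\leq k}|f(r)|,
\end{equation*}
and consider the condition
\begin{equation}
\int_{\R^N}|u_0|\log^+F(|u_0|)\,dx<\infty .  \label{log}
\end{equation}
If $f$ has polynomial growth of any degree, (\ref{log}) holds as soon as $u_0\log^+|u_0|\in L^1(\R^N)$.

Section 2 contains the definitions and the classical results that we use. In Section 3 we show that $f(u)$ is always locally in weak $L^1$, with a bound independent of $f$, see Theorem \ref{weak}. We deduce that $u$ is an entropy solution under condition (\ref{log}), see Theorem \ref{suff}. In Section 4 we prove that no condition at all is needed when $N=1$, see Theorem \ref{one}. Section 5 is devoted to counterexamples. Theorem \ref{two} shows that for the flux (\ref{osc}) the logarithm cannot be replaced by any function of slower growth. Thus \emph{Crandall's question has a positive answer for all fluxes and all data if and only if $N=1$}. Theorem \ref{three} shows that for $N\geq3$ integrability can fail on every open subset of $Q$. In Section 6 we apply the estimate of Section 3 to the equation
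\begin{equation*}
-\dv a(x,u,\nabla u)+\dv\Phi(u)=h .
\end{equation*}

\section{Notions of solutions}

For $k\in\R$ and $l>0$ we write
\begin{equation*}
\eta_k(r)=(r-k)^+,\qquad q_k(r)=\chi_{\{r>k\}}(f(r)-f(k)),\qquad T_l(r)=\max(-l,\min(l,r)).
\end{equation*}

\begin{definition}
A function $u\in L^1_{loc}(\overline Q)$ is an \textbf{entropy solution} of (\ref{P}) if $f(u)\in L^1_{loc}(\overline Q)$ and, for every $k\in\R$ and every nonnegative $\varphi\in\mathcal D(\R^{N+1})$,
\begin{align}
\int_Q\big(u\,\partial_t\varphi+f(u)\cdot\nabla\varphi\big)+\int_{\R^N}u_0\,\varphi(0)&=0, \label{eq}\\
\int_Q\big(\eta_k(u)\,\partial_t\varphi+q_k(u)\cdot\nabla\varphi\big)+\int_{\R^N}\eta_k(u_0)\,\varphi(0)&\geq0. \label{ent}
\end{align}
\end{definition}

Since $|r-k|=2\eta_k(r)-(r-k)$, this is the usual notion. When $u$ and $u_0$ are nonnegative, it is enough to check (\ref{ent}) for $k\geq0$, with equality for $k=0$.

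\begin{theorem}[\cite{Kr}, see also \cite{HoRi}]\label{kru}
For any $u_0\in L^\infty(\R^N)$, problem (\ref{P}) has a unique bounded entropy solution $u(t)=S_tu_0$, and uniqueness also holds in each $Q_T$. The semigroup $S_t$ preserves the order, and
\begin{equation}
\|S_tu_0-S_tv_0\|_1\leq\|u_0-v_0\|_1 . \label{con}
\end{equation}
If $u_0\in L^1\cap L^\infty$, then $u\in C([0,\infty);L^1(\R^N))$.
\end{theorem}

We also use a standard consequence of the $BV$ estimates and of uniqueness. If a sequence of fluxes converges uniformly, with bounded Lipschitz constants, then the solutions with a given bounded datum converge in $L^1_{loc}(\overline Q)$.

\begin{definition}
By (\ref{con}), $S_t$ extends from $L^1\cap L^\infty$ to a contraction of $L^1(\R^N)$. For $u_0\in L^1(\R^N)$, the function $u(t)=S_tu_0$ is the \textbf{abstract solution} of (\ref{P}).
\end{definition}

This is the solution of \cite{Cr}. Since $-u$ is the abstract solution for the flux $-f(-r)$ and the datum $-u_0$, any estimate on $\{u>0\}$ has a counterpart on $\{u<0\}$.

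\begin{remark}\label{dis}
Let $u_0\in L^1\cap L^\infty$ and $k\geq0$. Then $\eta_k(u)$ and $q_k(u)$ are integrable in $Q_T$. By cutting off and regularizing, (\ref{ent}) gives
\begin{equation}
\int_{Q_T}\big(\eta_k(u)\,\partial_t\varphi+q_k(u)\cdot\nabla\varphi\big)\geq-\int_{\R^N}\eta_k(u_0)\,\varphi(0) \label{lip}
\end{equation}
for every bounded Lipschitz function $\varphi\geq0$. Moreover the left side of (\ref{ent}) equals $\int_Q\varphi\,d\nu_k$, where $\nu_k=-\partial_t\eta_k(u)-\dv q_k(u)$ is a nonnegative measure such that $\nu_k(Q)\leq\int_{\R^N}\eta_k(u_0)$.
\end{remark}

\section{Sufficient conditions in any dimension}

The entropy inequalities control signed integrals of the flux, one for each level. The next lemma turns this information into a bound for the absolute value. Its proof uses the classical inversion formula for the identity minus the Hardy operator, see \cite{BeSh}.

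\begin{lemma}\label{har}
Let $v\geq0$ be measurable and finite a.e. on a measurable set $\Sigma$, with $\mu(k)=|\{v>k\}|<\infty$ for $k>0$. Let $g\in C([0,\infty))$ with $g(0)=0$, and let $\omega\geq0$ be bounded and nondecreasing on $[0,\infty)$. Assume that
\begin{equation}
\Big|\int_{\{v>k\}}\big(g(\min(v,l))-g(k)\big)\Big|\leq\omega(\mu(k))\qquad\text{for all }0<k<l. \label{hyp}
\end{equation}

(i) For any $\lambda>0$, $|\{|g(v)|>\lambda\}|\leq 2\lambda^{-1}\sup\omega$.

(ii) If $\omega(0+)=0$, then $\mu(k)g(k)\to0$ as $k\to\infty$.

(iii) If $\int_0^1\omega(s)s^{-1}ds<\infty$, then $g(v)$ is integrable on $\{v>k\}$ for any $k>0$.
\end{lemma}

\begin{proof}
Let $v^*(s)=\inf\{k\geq0:\mu(k)\leq s\}$, $s>0$, be the decreasing rearrangement of $v$, and set
\begin{equation*}
\overline\omega(s)=s\int_s^\infty\frac{\omega(\sigma)}{\sigma^2}\,d\sigma=\int_1^\infty\frac{\omega(s\tau)}{\tau^2}\,d\tau .
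\end{equation*}
Then $\omega\leq\overline\omega\leq\sup\omega$ and $\overline\omega(0+)=\omega(0+)$. Fix $l>0$ and define
\begin{equation*}
h(s)=g(\min(v^*(s),l)),\qquad H(s)=\frac1s\int_0^sh,\qquad \gamma(s)=s\,(H(s)-h(s)).
\end{equation*}
We claim that $|\gamma(s)|\leq\omega(s)$. Put $k=v^*(s)$. If $k\geq l$, then $\gamma(s)=0$. Suppose $k<l$. We have $\mu(k)\leq s$, $v^*>k$ on $(0,\mu(k))$ and $v^*=k$ on $(\mu(k),s]$. Hence $\gamma(s)$ is the integral in (\ref{hyp}), and the claim follows if $k>0$. If $k=0$, then $\{v>0\}$ has measure at most $s$, and we pass to the limit in (\ref{hyp}) by dominated convergence.

Now $H'(s)=-\gamma(s)/s^2$ a.e. Moreover $H(s)\to0$ as $s\to\infty$, because $h$ is bounded and tends to $0$. Therefore
\begin{equation}
H(s)=\int_s^\infty\frac{\gamma(\sigma)}{\sigma^2}\,d\sigma,\qquad\text{and}\qquad\Big|\int_0^sh\Big|\leq\overline\omega(s). \label{inv}
\end{equation}
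We write $h=H-\gamma/s$ and choose $l>v^*(s)$. This gives
\begin{equation}
|g(v^*(s))|\leq 2\,\overline\omega(s)/s\qquad\text{for all }s>0. \label{poi}
\end{equation}
Assertion (i) follows by equimeasurability. So does (iii), since
\begin{equation*}
\int_0^S\frac{\overline\omega(s)}{s}\,ds=\int_0^\infty\omega(\sigma)\,\frac{\min(\sigma,S)}{\sigma^2}\,d\sigma .
\end{equation*}
Finally the integral in (\ref{hyp}) equals $\int_0^{\mu(k)}h-\mu(k)g(k)$. Thus (\ref{inv}) implies $\mu(k)|g(k)|\leq2\,\overline\omega(\mu(k))$ whenever $\mu(k)>0$, which proves (ii).
\end{proof}

For a unit vector $e$, $\alpha\in\R$ and $d,T>0$, we consider the slab
\begin{equation*}
\Sigma=\{(t,x)\in Q_T:\ \alpha<x\cdot e<\alpha+d\}.
\end{equation*}

\begin{lemma}\label{slab}
Let $u$ be an abstract solution and $U(k)=\int_{\R^N}(u_0-k)^+dx$. For $0<k<l$,
\begin{equation}
\Big|\int_{\Sigma\cap\{u>k\}}\big(f(\min(u,l))-f(k)\big)\cdot e\Big|\leq 2d\,U(k). \label{two-lev}
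\end{equation}
Moreover $v=u^+$ and $g=f\cdot e$ satisfy (\ref{hyp}) on $\Sigma$, with
\begin{equation}
\omega(s)=2\inf_{\kappa\geq0}\big(d\,U(\kappa)+sF(\kappa)\big). \label{ome}
\end{equation}
\end{lemma}

\begin{proof}
The integrand in (\ref{two-lev}) is $(q_k(u)-q_l(u))\cdot e$, a globally Lipschitz function of $u$ vanishing at $0$. By (\ref{con}) we may then assume that $u_0$ is bounded. We take in (\ref{lip}) the functions $\varphi(x)=\min(d,(x\cdot e-\alpha)^+)$ and $d-\varphi$, and obtain $|\int_\Sigma q_k(u)\cdot e|\leq d\,U(k)$. The same holds at the level $l$, and (\ref{two-lev}) follows.

Next, $\mu(k)\leq T\|u_0\|_1/k$ is finite. Let $\kappa\geq0$. If $\kappa\leq k$, the integral in (\ref{two-lev}) is bounded by $2dU(\kappa)$. If $\kappa\geq l$, it is bounded by $2\mu(k)F(\kappa)$. If $k<\kappa<l$, we write $q_k-q_l=(q_k-q_\kappa)+(q_\kappa-q_l)$ and use one of these bounds for each term.
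\end{proof}

\begin{theorem}\label{weak}
Let $u_0\in L^1(\R^N)$ and let $u$ be the abstract solution of (\ref{P}).

(i) For any slab $\Sigma$ as above and any $\lambda>0$,
\begin{equation*}
\big|\{(t,x)\in\Sigma:\ |f(u)\cdot e|>\lambda\}\big|\leq\frac{4d\,\|u_0\|_1}{\lambda}.
\end{equation*}

(ii) If $f(u)\in L^1_{loc}(\overline Q)$, then $u$ is an entropy solution.
\end{theorem}

\begin{proof}
(i) The function (\ref{ome}) satisfies $\omega\leq2d\|u_0^+\|_1$. We apply Lemma \ref{har}(i) to $u^+$ and to $u^-$.

(ii) Since $U(\kappa)\to0$ as $\kappa\to\infty$, we have $\omega(0+)=0$. Let $K\subset\overline Q$ be compact. Lemma \ref{har}(ii), applied in each coordinate direction, shows that $|f(\pm l)|\,|K\cap\{\pm u>l\}|\to0$ as $l\to\infty$. Hence $f(T_l(u))\to f(u)$ and $q_k(T_l(u))\to q_k(u)$ in $L^1(K)$.

For $l>|k|$ we have $\eta_k\circ T_l=\eta_k-\eta_l$ and $T_l(r)=r-(r-l)^++(-r-l)^+$, and the fluxes decompose in the same way. By Remark \ref{dis}, for bounded data the pair $T_l(u)$, $T_l(u_0)$ satisfies (\ref{eq}) and (\ref{ent}) up to an error at most $\|\varphi\|_\infty\int_{\R^N}(|u_0|-l)^+dx$, as in the renormalized formulation of \cite{BCW}. This remains true for $u_0\in L^1(\R^N)$, because $f\circ T_l$ is globally Lipschitz. We conclude by letting $l\to\infty$.
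\end{proof}

\begin{theorem}\label{suff}
Let $u_0\in L^1(\R^N)$. The abstract solution of (\ref{P}) is an entropy solution in each of the following cases:

(i) $u_0$ satisfies (\ref{log});

(ii) on each of the half lines $r\geq1$ and $r\leq-1$, every function $f_i(r)/r$ is bounded from above or from below.
\end{theorem}

\begin{proof}
By Theorem \ref{weak} and by symmetry, it suffices to prove that $f_i(u)$ is integrable on $\Sigma\cap\{u>1\}$, where $\Sigma$ is a slab in the direction $e_i$.

(i) In (\ref{ome}) let $\kappa$ increase to $\sup\{k:F(k)\leq s^{-1/2}\}$. We get
\begin{equation*}
\omega(s)\leq2d\int_{\{F(|u_0|)>s^{-1/2}\}}|u_0|\,dx+2s^{1/2}.
\end{equation*}
By the Fubini theorem,
\begin{equation*}
\int_0^1\frac{\omega(s)}s\,ds\leq4d\int_{\R^N}|u_0|\log^+F(|u_0|)\,dx+4,
\end{equation*}
and Lemma \ref{har}(iii) applies.

(ii) Suppose for instance that $f_i(r)\geq-Cr$ for $r\geq1$, with $C\geq0$. The functions $f_i(\min(u,l))+Cu$, $l>1$, are nonnegative on $\Sigma\cap\{u>1\}$. By (\ref{two-lev}) their integrals are bounded independently of $l$, and we use the Fatou lemma.
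\end{proof}

\begin{remark}
Case (ii) is elementary. It contains all polynomial fluxes, in particular those of \cite{SeSi}, for all data in $L^1$ and down to $t=0$. It shows that an obstruction can only come from oscillations of $f$. The proof of Theorem \ref{weak} also shows that (\ref{eq}) always holds as a principal value, obtained by integrating over $\{|u|\leq l\}$ and letting $l\to\infty$.
\end{remark}

\section{The one-dimensional case}

On the line the oscillations of $f$ do no harm.

\begin{theorem}\label{one}
Let $N=1$ and $u_0\in L^1(\R)$. There is an absolute constant $C$ such that, for all $a,T>0$, the abstract solution satisfies
\begin{equation}
\int_{Q_T\cap\{|u|>a\}}|f(u)|\leq\frac{C\|u_0\|_1}{a}\big(\|u_0\|_1+TF(a)\big). \label{est1}
\end{equation}
In particular $u$ is an entropy solution.
\end{theorem}

We need two interaction estimates. They belong to the family of div-curl inequalities introduced in \cite{Ta}, see also \cite{GoPe}. For related bounds with a nonconvex flux, see \cite{Ma}.

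\begin{lemma}\label{int}
Let $N=1$, $u_0\in L^1\cap L^\infty$, $m\geq\|u_0\|_1$ and $\tau>0$.

(i) For any $k>0$,
\begin{equation*}
\Big|\int_{Q_\tau\cap\{u>k\}}f(u)\Big|\leq\frac mk\big(2U(k)+\tau|f(k)|\big).
\end{equation*}

(ii) Let $0<k_1<k_3$, $0<\theta<1$, and
\begin{equation*}
k_2=\theta k_1+(1-\theta)k_3,\qquad D=f(k_2)-\theta f(k_1)-(1-\theta)f(k_3).
\end{equation*}
If $\|u(t)^+\|_\infty>k_3$ for all $t\in(0,\tau)$, then $\tau|D|\leq3U(k_1)$.
\end{lemma}

\begin{proof}
(i) The function $V(t,x)=\int_{-\infty}^xu(t,y)\,dy$ satisfies $|V|\leq m$, $\partial_xV=u$ and $\partial_tV=-f(u)$. Taking $\varphi=m\pm V$ in (\ref{lip}), we find
\begin{equation*}
\Big|\int_{Q_\tau\cap\{u>k\}}\big(kf(u)-uf(k)\big)\Big|\leq2mU(k),
\end{equation*}
and (i) follows.

(ii) Changing $x$ into $-x$ and $f$ into $-f$ if necessary, we may assume that $D\leq0$. Set $\eta=\eta_{k_3}(u)$, $q=q_{k_3}(u)$, and
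\begin{equation*}
h=\big(\theta\eta_{k_1}+(1-\theta)\eta_{k_3}-\eta_{k_2}\big)(u),\qquad p=\big(\theta q_{k_1}+(1-\theta)q_{k_3}-q_{k_2}\big)(u).
\end{equation*}
Then $0\leq h\leq\eta_{k_1}(u)$. By Remark \ref{dis}, $\nu=\partial_th+\partial_xp$ is a measure of total variation at most $2U(k_1)$. On $\{u>k_3\}$ we have $h=0$ and $p=D$, while $\eta=q=0$ elsewhere. Thus
\begin{equation}
\eta p-qh=D\eta. \label{det}
\end{equation}
We denote by a superscript $\varepsilon$ the convolution with a nonnegative mollifier in $(t,x)$ which averages over later times. Let $P^\varepsilon(t,x)=\int_{-\infty}^x\eta^\varepsilon(t,y)\,dy$. The entropy inequality gives $\partial_tP^\varepsilon\leq-q^\varepsilon$. With $\phi(s)=1-e^{-ns}$ we deduce
\begin{equation*}
\frac d{dt}\int_\R\phi(P^\varepsilon)h^\varepsilon dx\leq\int_\R\phi'(P^\varepsilon)\big(\eta^\varepsilon p^\varepsilon-q^\varepsilon h^\varepsilon\big)dx+\int_\R|\nu^\varepsilon|\,dx .
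\end{equation*}
The integral on the left lies between $0$ and $U(k_1)$. We integrate over $(0,\tau)$ and let $\varepsilon\to0$, which is allowed since $\eta,q,h,p\in L^1\cap L^\infty(Q_{\tau+1})$ and $P^\varepsilon$ converges pointwise. By (\ref{det}),
\begin{equation*}
|D|\int_0^\tau\phi\Big(\int_\R\eta(t,x)\,dx\Big)dt\leq3U(k_1).
\end{equation*}
The inner integral is positive for every $t\in(0,\tau)$, and we let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
By the Fatou lemma we may assume that $u_0$ is bounded. By symmetry we only consider the set $\{u>a\}$. Let $m=\|u_0\|_1$.

\textbf{(i) Choice of the levels.} Put $a_0=a$ and fix $\lambda_0>F(a)$. Given $a_i$ and $\lambda_i$, let $a_{i+1}$ be the smallest $k$ such that $f$ takes both values $4\lambda_i$ and $-4\lambda_i$ on $[0,k]$, and let $\lambda_{i+1}=\max_{[0,a_{i+1}]}|f|$. If there is no such $k$, we set $a_j=\infty$ for all $j>i$ and stop. We have $a_{i+1}>a_i$ and $\lambda_{i+1}\geq4\lambda_i$ as long as the construction goes on, so that $a_i\to\infty$. By construction,
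\begin{equation}
\text{either }f\geq-4\lambda_i\text{ on }[0,a_{i+1}],\quad\text{or }f\leq4\lambda_i\text{ on }[0,a_{i+1}]. \label{side}
\end{equation}
Suppose that $a_{i+1}<\infty$. Then $|f|$ takes the value $\lambda_{i+1}$ at some $c_i\in(a_i,a_{i+1})$ such that $f(c_i)$ and $f(a_{i+1})$ have opposite signs. Since $|f(a_i)|\leq\lambda_i$, the number $D$ associated to $(a_i,c_i,a_{i+1})$ satisfies
\begin{equation}
|D|\geq\lambda_{i+1}-\lambda_i\geq\tfrac34\lambda_{i+1}. \label{gap}
\end{equation}

\textbf{(ii) Choice of the times.} The function $\|u(t)^+\|_\infty$ is nonincreasing, so that
\begin{equation*}
J_i=\{t\in(0,T):\ a_i<\|u(t)^+\|_\infty\leq a_{i+1}\}
\end{equation*}
is an interval. We discard the empty ones and call $t_i$ the left end of $J_i$. By continuity in $L^1$ we have $u(t_i)\leq a_{i+1}$. Thus, for $i\geq1$,
\begin{equation}
E_i:=\int_\R(u(t_i)-a_{i-1})^+dx\leq m\Big(1-\frac{a_{i-1}}{a_{i+1}}\Big). \label{Ei}
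\end{equation}
We apply Lemma \ref{int} with initial time $t_i$. Part (ii), at the levels $(a_{i-1},c_{i-1},a_i)$, and (\ref{gap}) give
\begin{equation}
\lambda_i|J_i|\leq4E_i\qquad(i\geq1). \label{len}
\end{equation}
By (\ref{side}) we have $|f|\leq\pm f+8\lambda_i$ on $[0,a_{i+1}]$, for one of the two signs. Then part (i) gives
\begin{equation}
\int_{J_i}\int_{\{u>a_i\}}|f(u)|\leq\frac m{a_i}\Big(2\int_\R(u(t_i)-a_i)^+dx+9\lambda_i|J_i|\Big). \label{top}
\end{equation}

\textbf{(iii) Summation.} For $i=0$ the right side of (\ref{top}) is at most $m(2m+9\lambda_0T)/a$. For $i\geq1$ it is at most $38mE_i/a_{i-1}$, by (\ref{len}). If $0\leq j<i$, the set where $t\in J_i$ and $a_j<u\leq a_{j+1}$ has measure at most $m|J_i|/a_j$, and on it $|f(u)|\leq4^{j+1-i}\lambda_i$. Using (\ref{len}), then (\ref{Ei}) and $a_j\leq a_{i-1}$, we obtain for $i\geq1$
\begin{equation*}
\int_{J_i}\int_{\{u>a\}}|f(u)|\leq42\,m\sum_{j<i}4^{j+1-i}\,\frac{E_i}{a_j}\leq42\,m^2\sum_{j<i}4^{j+1-i}\Big(\frac1{a_j}-\frac1{a_{i+1}}\Big).
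\end{equation*}
For fixed $n=i-j$, the last differences add up to at most $(n+1)/a$. Since $\sum_{n\geq1}(n+1)4^{1-n}<\infty$, we get (\ref{est1}) after letting $\lambda_0\to F(a)$. The last assertion follows from Theorem \ref{weak}.
\end{proof}

\section{Nonintegrable fluxes}

The examples rest on a family of explicit solutions in the plane. Each one is a rarefaction wave in the variable $x_2$, cut off along a surface made of particle paths.

\begin{proposition}\label{exp}
Let $N=2$, $v\geq1$, $A>0$, and $f(r)=(r\beta(r),r^2)$ on $[0,v]$, where $\beta\in C^1([0,v])$, $\beta(0)=0$ and
\begin{equation}
|\beta'(r)|\leq Ar,\qquad\Big|\int_r^v\frac{\beta'(s)}{s^2}\,ds\Big|\leq A\qquad\text{for }0<r\leq v. \label{bet}
\end{equation}
Let $M\in C^1(\R)$ satisfy $|M'|\leq1/(2A)$ and $\{M>0\}\subset(-R,R)$, and put $\overline M=\max M^+$. Let $u$ be the entropy solution with datum
\begin{equation*}
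u_0=v\,\chi_{\{0<vx_2<M(x_1)\}}.
\end{equation*}
Then $u(t)$ vanishes outside the rectangle
\begin{equation}
|x_1|\leq R+A\overline M,\qquad0\leq x_2\leq\overline M/v+2(\overline Mt)^{1/2}, \label{sup}
\end{equation}
and, for $T\geq\overline M/v$,
\begin{equation}
\int_{Q_T}|f_1(u)|\geq\|M^+\|_2^2\int_{\sqrt v}^v\frac{|\beta(r)|}{r^3}\,dr. \label{low}
\end{equation}
\end{proposition}

\begin{proof}
The function $w=\min(v,x_2^+/(2t))$ is a locally Lipschitz solution of the equation in $Q$. Let $z=\int_0^{x_2}w$. Then
\begin{equation*}
\partial_2z=w,\qquad\partial_tz=-w^2,\qquad w=\rho(t,z),\quad\text{where }\rho(t,z)=\min\big(v,\sqrt{z/t}\,\big).
\end{equation*}
Set $X(t,z)=\int_0^t\beta(\rho(\tau,z))\,d\tau$. Differentiating and substituting $\tau=z/s^2$, we find for $z>0$
\begin{equation*}
\partial_zX=\int_{\rho(t,z)}^v\frac{\beta'(s)}{s^2}\,ds .
\end{equation*}
Hence $|\partial_zX|\leq A$ and $|X|\leq Az$. We claim that
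\begin{equation}
u=w\,\chi_{\{\Psi>0\}},\qquad\text{where }\Psi=M\big(x_1-X(t,z)\big)-z. \label{for}
\end{equation}

The function $\Psi$ is locally Lipschitz. With $c(r)=(\beta(r),r)$, we have on $\{x_2>0\}$
\begin{equation*}
\partial_1\Psi=M',\qquad\partial_2\Psi=-w\,(1+M'\partial_zX),\qquad\partial_t\Psi+c(w)\cdot\nabla\Psi=0.
\end{equation*}
Let $k\geq0$, and let $\theta$ be smooth and nondecreasing. The field $(\eta_k(w),q_k(w))$ is divergence free in $(t,x)$. Thus the divergence of $\theta(\Psi)(\eta_k(w),q_k(w))$ vanishes where $w\leq k$. Where $w>k$ it is the product of $\theta'(\Psi)$ by
\begin{align*}
\eta_k(w)\,\partial_t\Psi+q_k(w)\cdot\nabla\Psi&=k\,(c(w)-c(k))\cdot\nabla\Psi\\
&=k\big[(\beta(w)-\beta(k))M'-w(w-k)(1+M'\partial_zX)\big]\\
&\leq kw(w-k)\,(2A|M'|-1)\leq0 .
\end{align*}
For $k=0$ this quantity is zero. Letting $\theta$ tend to $\chi_{(0,\infty)}$, we see that the function (\ref{for}) satisfies the equation and the entropy inequalities in $Q$. It is bounded and tends a.e. to $u_0$ as $t\to0$. The claim follows from uniqueness.

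Where $u\neq0$ we have $0<z<\overline M$, $|x_1-X|<R$ and $x_2=z/\rho+t\rho$. This gives (\ref{sup}). For fixed $t$, the map $(x_1,x_2)\mapsto(\xi,z)$, with $\xi=x_1-X(t,z)$, is a diffeomorphism of the upper half plane with Jacobian $w$. Hence
\begin{equation*}
\int_{Q_T}|f_1(u)|=\int_{\{0<z<M(\xi)\}}\int_0^T|\beta(\rho(t,z))|\,dt\,dz\,d\xi .
\end{equation*}
We keep only the times $z/v^2<t<z/v$ and substitute $t=z/r^2$. The inner integral is then at least $2z\int_{\sqrt v}^v|\beta(r)|r^{-3}dr$, and (\ref{low}) follows.
\end{proof}

\begin{lemma}\label{b0}
Let $\beta_0(r)=r^2L(r)\sin L(r)$. There are $C_0,c_0>0$ such that, for all large $v$, the function $\beta_0$ satisfies (\ref{bet}) with $A=C_0\log v$, and
\begin{equation*}
\int_{\sqrt v}^v\frac{|\beta_0(r)|}{r^3}\,dr\geq c_0\log^2v .
\end{equation*}
\end{lemma}

\begin{proof}
Since $0\leq rL'\leq2$ and $|\sin L|\leq L$, we have $|\beta_0'|\leq6rL$. We integrate by parts and use $2/s=L'(s)+2/(s(1+s^2))$. This gives
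\begin{equation*}
\int_r^v\frac{\beta_0'(s)}{s^2}\,ds=\Big[L\sin L+\sin L-L\cos L\Big]_r^v+\int_r^v\frac{2L\sin L}{s(1+s^2)}\,ds,
\end{equation*}
where the last integral is bounded. Thus (\ref{bet}) holds. Since $1/r\geq L'/2$, the integral in the statement is at least $\frac12\int y|\sin y|\,dy$, taken over $\log(1+v)<y<\log(1+v^2)$.
\end{proof}

\subsection{Case $N\geq2$: optimality of the logarithm}

\begin{theorem}\label{two}
Let $N\geq2$ and let $f$ be the real analytic flux (\ref{osc}). Let $\psi:[0,\infty)\to[0,\infty)$ satisfy $\liminf_{r\to\infty}\psi(r)/\log r=0$. Then there exists $u_0\geq0$, with compact support, such that
\begin{equation*}
\int_{\R^N}u_0\,(1+\psi(u_0))\,dx<\infty\qquad\text{and}\qquad f(u)\notin L^1_{loc}(\overline Q).
\end{equation*}
In particular the abstract solution $u$ is not an entropy solution.
\end{theorem}

\begin{proof}
It is enough to treat $N=2$; for $N>2$ one multiplies the datum and the solution by the characteristic function of $(0,1)^{N-2}$.

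Fix a nonzero $M_0\in C_c^1((-1,1))$ with $0\leq M_0\leq1$ and $|M_0'|\leq1$. Let $(v_j)_{j\geq1}$ be an increasing sequence of large numbers with $3v_j^{-1/2}<2^{-j}$, and put $A_j=C_0\log v_j\geq1$. Let $u_j$ be the solution given by Proposition \ref{exp} for $\beta_0$, $v_j$ and $M=M_0/(2A_j)$, translated by $2^{-j}$ in the direction $x_2$. Its datum takes the values $0$ and $v_j$, and has mass at most $1/A_j$. By (\ref{sup}), for $t\leq1/v_j$ the function $u_j(t)$ is supported in
\begin{equation*}
K_j=[-2,2]\times\big[2^{-j},\,2^{-j}+3v_j^{-1/2}\big].
\end{equation*}
These compact sets are pairwise disjoint. By (\ref{low}) and Lemma \ref{b0}, there is $c_1>0$, independent of $j$ and of the sequence, such that
\begin{equation*}
\int_0^{1/v_j}\int_{K_j}|f_1(u_j)|\geq c_1 .
\end{equation*}

Choose a Lipschitz function $\phi_j$, with constant $\Lambda_j\geq1$, such that $0\leq\phi_j\leq|f_1|$ on $\R$ and $\phi_j=|f_1|$ on $[0,v_j]$. We select the $v_n$ inductively so that
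\begin{equation*}
\frac{1+\psi(v_n)}{A_n}\leq2^{-n},\qquad\frac1{A_n}\leq\frac{2^{-n}c_1}{2\Lambda_j}\quad\text{for all }j<n .
\end{equation*}
Then $u_0=\sum_nu_n(0)$ has the required integrability. In $Q_{1/v_j}$ the sum $u_1+\dots+u_j$ is a bounded entropy solution, since the supports are disjoint. By (\ref{con}),
\begin{equation*}
\int_0^{1/v_j}\int_{K_j}|f_1(u)|\geq\int_0^{1/v_j}\int_{K_j}\phi_j(u)\geq c_1-\Lambda_j\sum_{n>j}\|u_n(0)\|_1\geq\frac{c_1}2 .
\end{equation*}
Summing over $j$, we see that $f_1(u)$ is not integrable on $(0,1)\times[-2,2]\times[0,1]$.
\end{proof}

\begin{remark}
For the flux (\ref{osc}), every integrable datum in $L\log L$ gives an entropy solution, by Theorem \ref{suff}. Among the classes defined by a condition $\int|u_0|\psi(|u_0|)<\infty$, the class $L\log L$ is therefore the widest one which is admissible for all fluxes of polynomial growth. This answers the question of \cite{SeSi} in that scale.
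\end{remark}

\subsection{Case $N\geq3$: failure at positive times}

In Theorem \ref{two} the singularity is located at $t=0$. With one more variable it can be placed anywhere.

\begin{theorem}\label{three}
Let $N\geq3$. There exist $f\in C^\infty(\R;\R^N)$ and a dense $G_\delta$ subset $\mathcal G$ of $L^1(\R^N)$ such that, for every $u_0\in\mathcal G$, the abstract solution satisfies
\begin{equation*}
\int_{\mathcal O}|f(u)|=\infty\qquad\text{for every nonempty open set }\mathcal O\subset Q .
\end{equation*}
\end{theorem}

The building block is a thin and high pulse travelling in the direction $x_3$. In each plane that it crosses, it leaves behind a datum of the type of Proposition \ref{exp}.

\begin{lemma}\label{blo}
Let $N\geq3$ and $n\geq1$. There is $R=R(n,N)$ with the following property. For every $\Lambda>0$ there exist a Lipschitz flux $g$, with compact support in $[0,\infty)$, and a bounded entropy solution $W\geq0$ for this flux, such that $\|W(0)\|_1\leq R$, $W(t)$ vanishes outside the ball $B_R$ for $t\leq n$, and
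\begin{equation}
\int_I\int_{\R^N}|g(W)|\geq\Lambda\qquad\text{for every interval }I\subset(0,n)\text{ of length }1/n. \label{big}
\end{equation}
\end{lemma}

\begin{proof}
As above we may assume that $N=3$. Let $v$ be large and $\beta=\beta_0/(C_0\log v)$. Then (\ref{bet}) holds with $A=1$, and $|\beta(r)|\leq r^2/2$ on $[0,v]$. Fix $M\in C^1_c(\R)$ with $0\leq M\leq n+1$, $|M'|\leq1/2$, and $M=n+1$ on $[0,1]$. For $s>0$, let $u_s(t,x_1,x_2)$ be the solution (\ref{for}) associated to $M-s$.

Put $V=3v^3$ and $\delta=v/V$. Let $Z(r)=r$ on $[0,v]$ and $Z(r)=v(V-r)/(V-v)$ on $[v,V]$. We define
\begin{equation*}
g(r)=\big(Z\beta(Z),\;Z^2,\;(r-v)^+\big),\qquad Z=Z(r),\quad0\leq r\leq V,
\end{equation*}
and extend $g$ to a Lipschitz function supported in $[0,V+1]$. With
\begin{equation*}
\Gamma=(1-\delta)t+\delta\,(M(x_1)-vx_2)-x_3,
\end{equation*}
we set
\begin{equation*}
W(t,x)=
\begin{cases}
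0&\text{if }x_3<0,\\
u_{x_3}(t-x_3,x_1,x_2)&\text{if }0<x_3<t,\\
V\chi_{\{x_2>0,\ \Gamma>0\}}&\text{if }x_3>t.
\end{cases}
\end{equation*}
Let us check the entropy inequality for $0\leq k<V$, with equality for $k=0$. Here $q_k$ is built from $g$.

\textbf{(i) The region $x_3<t$.} There $W\leq v$, so the third component of $q_k(W)$ is zero. The variable $x_3$ is only a parameter, and we apply Proposition \ref{exp}.

\textbf{(ii) The region $x_3>t$.} With $Z=Z(k)$ we have
\begin{equation*}
\eta_k(V)=V-k,\qquad q_k(V)=\big(-Z\beta(Z),\;-Z^2,\;V-\max(k,v)\big).
\end{equation*}
The face $x_2=0$ contributes to the divergence with the sign of $-Z^2$. The face $\Gamma=0$ contributes with the sign of
\begin{equation*}
\eta_k(V)\,\partial_t\Gamma+q_k(V)\cdot\nabla\Gamma=-Z\,\big[1-\delta+\delta M'\beta(Z)-\delta vZ\big].
\end{equation*}
We have used the identity $(1-\delta)(V-k)-V+\max(k,v)=-(1-\delta)Z$, valid both for $k\leq v$ and for $k\geq v$. The bracket is at least $1-\delta(1+5v^2/4)>0$. Both contributions are thus nonpositive, and they vanish for $k=0$.

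\textbf{(iii) The hyperplane $x_3=t$.} On it $W$ has the strong traces $v\chi_D$ and $V\chi_D$, with the same set $D=\{0<vx_2<M(x_1)-t\}$. The normal entropy flux is proportional to $(q_k)_3-\eta_k$. This function is constant on $[v,V]$, because $g_3'=1$ there. Hence the hyperplane gives no contribution.

So $W$ is an entropy solution. Its datum is $V$ times the characteristic function of $\{x_2>0,\ 0<x_3<\delta(M(x_1)-vx_2)\}$, and has mass $\frac12\|M\|_2^2$. By (\ref{sup}) and the form of $\Gamma$, the support of $W(t)$ for $t\leq n$ is bounded independently of $v$.

Finally let $s$ belong to the first half of $I$. Then $M-s\geq1$ on $[0,1]$. For $v\geq2n(n+1)$ we can apply (\ref{low}) to $u_s$ with $T=1/(2n)$. Integrating in $s$ and using Lemma \ref{b0}, we obtain
\begin{equation*}
\int_I\int_{\R^3}|g_1(W)|\geq\frac{c_0\log v}{2nC_0},
\end{equation*}
which exceeds $\Lambda$ for large $v$.
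\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Starting from $f^0=0$ and $a_0=1$, we construct smooth fluxes $f^n$ and increasing numbers $a_n\geq n$, such that $f^n$ has compact support in $(0,a_n)$ and $f^n=f^{n-1}$ on $(-\infty,a_{n-1}]$. We require the following property.

\smallskip
$(P_n)$ \emph{There are $r\in(0,1/n]$ and a function $\zeta$ on $B_{3r}$, with $0\leq\zeta\leq a_n$ and $\int_{B_{3r}}(\zeta+n)\leq1/n$, such that, whenever $u_0=\zeta$ in $B_{3r}$ and $|u_0|\leq n$ elsewhere, the solution for the flux $f^n$ satisfies}
\begin{equation*}
\int_{j/n}^{(j+1)/n}\int_{B_r}|f^n(u)|\geq n\qquad\text{for }j=0,\dots,n^2-1 .
\end{equation*}

\textbf{(i) A Lipschitz flux.} Let $a=\max(a_{n-1},n)$ and $K=\max|f^{n-1}|$, and let $R$ be given by Lemma \ref{blo}. For $r>0$ put $b=a+1+Kn/r$ and $\varepsilon=r/R$. Since $N>1$, we can fix $r\leq1/n$ so small that
\begin{equation*}
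(b+n)|B_{3r}|+\varepsilon^NR\leq1/n .
\end{equation*}
We then take $g$ and $W$ from Lemma \ref{blo}, with $\Lambda=(n+1)\varepsilon^{-N-1}$. The function $\overline u(t,x)=b+W(t,x/\varepsilon)$ is an entropy solution for the flux $\tilde f=f^{n-1}+\varepsilon g(\cdot-b)$. By (\ref{big}),
\begin{equation}
\int_{j/n}^{(j+1)/n}\int_{B_r}|\tilde f(\overline u)|\geq n+1\qquad\text{for }j=0,\dots,n^2-1. \label{bar}
\end{equation}
Let $\zeta=\overline u(0)$ on $B_{3r}$. Let $\underline u$ be the solution for $\tilde f$ whose datum is $\zeta$ in $B_{3r}$ and $-n$ elsewhere. We claim that $\underline u=\overline u$ in $(0,n)\times B_r$.

Indeed $y=\overline u-\underline u$ is nonnegative. For $|x|>r$ and $t<n$ we have $\overline u=b$. Since $\tilde f=0$ on $[a,b]$, at these points
\begin{equation*}
|\tilde f(\overline u)-\tilde f(\underline u)|\leq K\chi_{\{\underline u<a\}}\leq\frac{Ky}{b-a}\leq\frac rn\,y .
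\end{equation*}
Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $(-\infty,2r]$ and $\theta=0$ on $[3r,\infty)$. For $t<n$ the derivatives of $\theta(|x|+rt/n)$ vanish in $B_r$. We test the difference of the two equations with this function, and find that $\int y\,\theta(|x|+rt/n)\,dx$ is nonincreasing on $[0,n]$. It is zero at $t=0$, and the claim follows.

\textbf{(ii) Regularization.} Let $g_\sigma$ be a mollification of $g$ at a scale $\sigma<1$, and $f^n=f^{n-1}+\varepsilon g_\sigma(\cdot-b)$. Let $\underline u_\sigma$ and $\overline u_\sigma$ be the solutions for this flux with the data of $\underline u$ and $\overline u$. Any solution $u$ as in $(P_n)$ lies between them. As $\sigma\to0$, both tend to $\overline u$ in $L^1((0,n)\times B_r)$. Therefore $f^n(u)$ tends to $\tilde f(\overline u)$ in this space, uniformly with respect to $u_0$. By (\ref{bar}), $(P_n)$ holds when $\sigma$ is small and $a_n$ is large.

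\textbf{(iii) Conclusion.} Let $f=f^n$ on $(-\infty,a_n]$. This defines a smooth flux. By the maximum principle every $(P_n)$ holds with $f$ in place of $f^n$. For a ball $\mathcal O\subset Q$ and an integer $\lambda$, let $\mathcal G_{\mathcal O,\lambda}$ be the set of $u_0\in L^1(\R^N)$ such that $\int_{\mathcal O}|f(u)|>\lambda$. It is open, by (\ref{con}) and the Fatou lemma.

To see that it is dense, let $u_0\in L^1\cap L^\infty$, and take $n>\max(\lambda,\|u_0\|_\infty)$ large. Then $\mathcal O$ contains a cylinder $(j/n,(j+1)/n)\times B_{1/n}(x_0)$ with $j<n^2$. We replace $u_0$ by $\zeta(\cdot-x_0)$ in $B_{3r}(x_0)$. The new datum lies in $\mathcal G_{\mathcal O,\lambda}$, at distance at most $1/n$ from $u_0$. By the Baire theorem we can take for $\mathcal G$ the intersection of the sets $\mathcal G_{\mathcal O,\lambda}$, over all $\lambda$ and all balls with rational center and radius.
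\end{proof}

\begin{remark}
One case is not decided here. For $N=2$ we do not know whether $f(u)$ is always locally integrable in the open set $Q$, that is, away from $t=0$.
\end{remark}

\section{Some results for elliptic equations}

Let $\Omega\subset\R^N$ be open and bounded, $1<p<N$, $h\in L^1(\Omega)$, and let $\Phi:\R\to\R^N$ be continuous with $\Phi(0)=0$. We consider
\begin{equation}
-\dv a(x,u,\nabla u)+\dv\Phi(u)=h\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega. \label{E}
\end{equation}
Here $a$ is a Carath\'eodory function such that $a(x,r,\xi)\cdot\xi\geq\alpha|\xi|^p$ and $|a(x,r,\xi)|\leq C|\xi|^{p-1}+b(x)$, with $\alpha>0$ and $b\in L^{p'}(\Omega)$. Renormalized solutions were introduced for this equation in \cite{BGDM}, because $\Phi(u)$ was not known to be integrable; see also \cite{BCO}.

We write $\mathbf a=a(x,u,\nabla u)$. A measurable function $u$, finite a.e., is a \textbf{renormalized solution} of (\ref{E}) if $T_k(u)\in W_0^{1,p}(\Omega)$ for all $k>0$, if $n^{-1}\int_{\{n<|u|<2n\}}\mathbf a\cdot\nabla u\to0$, and if
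\begin{equation}
\int_\Omega(\mathbf a-\Phi(u))\cdot\nabla(S(u)\varphi)=\int_\Omega hS(u)\varphi \label{ren}
\end{equation}
for every Lipschitz $S$ with compact support and every $\varphi\in W_0^{1,p}(\Omega)\cap L^\infty(\Omega)$. When $S$ vanishes near $0$, any $\varphi\in C^1(\R^N)$ is also admissible.

\begin{theorem}\label{ell}
Let $u$ be a renormalized solution of (\ref{E}). Then $\Phi(u)\in L^{1,\infty}(\Omega)$. If $h\log^+|h|\in L^1(\Omega)$, then $\Phi(u)\in L^1(\Omega)$ and the equation holds in $\mathcal D'(\Omega)$.
\end{theorem}

\begin{proof}
Let $\sigma_{k,\varepsilon}(r)=\min(1,(r-k)^+/\varepsilon)$. The term in $\Phi$ disappears from (\ref{ren}) when the test function depends only on $u$. Hence the usual estimates hold:
\begin{equation}
\alpha\int_\Omega|\nabla T_k(u)|^p\leq k\|h\|_1,\qquad\int_\Omega\sigma_{k,\varepsilon}'(\pm u)\,\mathbf a\cdot\nabla u\leq\int_{\{\pm u>k\}}|h|. \label{ene}
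\end{equation}
By \cite{BBGGPV}, the first one implies $|\nabla u|^{p-1}\in L^{N/(N-1),\infty}(\Omega)$. Thus $\mathbf a\in L^\tau(\Omega)$ for some $\tau>1$. An integration by parts gives
\begin{equation}
\int_\Omega\Phi(u)\cdot\nabla(S(u)\varphi)=\int_\Omega\Big(S(u)\Phi(u)-\int_0^uS'(r)\Phi(r)\,dr\Big)\cdot\nabla\varphi . \label{ipp}
\end{equation}

Let $\Omega\subset B_R$ and $0<k<l$. We take $S=\sigma_{k,\varepsilon}-\sigma_{l,\varepsilon}$ and $\varphi=x_i$ in (\ref{ren}), and let $\varepsilon\to0$. From (\ref{ene}) and (\ref{ipp}),
\begin{equation*}
\Big|\int_{\{u>k\}}\big(\Phi_i(\min(u,l))-\Phi_i(k)\big)\Big|\leq\int_{\{u>k\}}G,\qquad G=3R|h|+|\mathbf a| .
\end{equation*}
This is (\ref{hyp}) for $v=u^+$, with $\omega(s)=\int_0^sG^*$, and the same argument applies to $u^-$. Lemma \ref{har}(i) gives the first assertion. Next,
\begin{equation*}
\int_0^1\frac{\omega(s)}s\,ds=\int_0^1G^*(s)\log\frac1s\,ds,
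\end{equation*}
which is finite when $G\in L\log L$, see \cite{BeSh}. Under our assumption on $h$, Lemma \ref{har}(iii) and (ii) then show that $\Phi(u)\in L^1(\Omega)$ and that $\Phi(T_l(u))\to\Phi(u)$ in $L^1(\Omega)$.

Finally we take $S(r)=1-\sigma_{l,\varepsilon}(|r|)$ and $\varphi\in\mathcal D(\Omega)$. As $\varepsilon\to0$ we obtain
\begin{equation*}
\Big|\int_{\{|u|\leq l\}}(\mathbf a\cdot\nabla\varphi-h\varphi)-\int_\Omega\Phi(T_l(u))\cdot\nabla\varphi\Big|\leq\|\varphi\|_\infty\int_{\{|u|>l\}}|h|,
\end{equation*}
and it remains to let $l\to\infty$.
\end{proof}

\begin{remark}
In contrast with (\ref{log}), the condition on $h$ does not depend on the flux. We do not claim that it is optimal for (\ref{E}).
\end{remark}

\begin{thebibliography}{99}

\bibitem{BBGGPV} Ph. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre and J. L. V\'azquez, \emph{An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 22 (1995), 241--273.

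\bibitem{BCW} Ph. B\'enilan, J. Carrillo and P. Wittbold, \emph{Renormalized entropy solutions of scalar conservation laws}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 313--327.

\bibitem{BeSh} C. Bennett and R. Sharpley, \emph{Interpolation of operators}, Academic Press, 1988.

\bibitem{BCO} L. Boccardo, G. Croce and L. Orsina, \emph{Existence of solutions for some noncoercive elliptic problems involving derivatives of nonlinear terms}, arXiv:1206.3694.

\bibitem{BGDM} L. Boccardo, D. Giachetti, J. I. D\'{\i}az and F. Murat, \emph{Existence and regularity of renormalized solutions for some elliptic problems involving derivatives of nonlinear terms}, J. Differential Equations 106 (1993), 215--237.

\bibitem{Cr} M. G. Crandall, \emph{The semigroup approach to first order quasilinear equations in several space variables}, Israel J. Math. 12 (1972), 108--132.

\bibitem{GoPe} F. Golse and B. Perthame, \emph{Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam. 29 (2013), 1477--1504.

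\bibitem{GoPa} A. Yu. Goritskii and E. Yu. Panov, \emph{Locally bounded generalized entropy solutions to the Cauchy problem for a first-order quasilinear equation}, Trudy Mat. Inst. Steklova 236 (2002), 120--133.

\bibitem{HoRi} H. Holden and N. H. Risebro, \emph{Front tracking for hyperbolic conservation laws}, 2nd ed., Springer, 2015.

\bibitem{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970), 228--255.

\bibitem{Ma} E. Marconi, \emph{Regularity estimates for scalar conservation laws in one space dimension}, J. Hyperbolic Differ. Equ. 15 (2018), 623--691.

\bibitem{Pa} E. Yu. Panov, \emph{On generalized entropy solutions of the Cauchy problem for a first-order quasilinear equation in the class of locally summable functions}, Izv. Math. 66 (2002), 1171--1218.

\bibitem{Pe} B. Perthame, \emph{Kinetic formulation of conservation laws}, Oxford University Press, 2002.

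\bibitem{Se} D. Serre, \emph{Source-solutions for the multi-dimensional Burgers equation}, Arch. Ration. Mech. Anal. 239 (2021), 95--116; arXiv:2002.07428.

\bibitem{SeSi} D. Serre and L. Silvestre, \emph{Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates}, Arch. Ration. Mech. Anal. 234 (2019), 1391--1411; arXiv:1808.07467.

\bibitem{Ta} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, in Nonlinear analysis and mechanics: Heriot-Watt Symposium, Vol. IV, Pitman, 1979, 136--212.

\end{thebibliography}

\end{document}
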